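# The σ_k-Yamabe problem in dimensions up to 26, and for generic metrics in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the σ_k-Yamabe problem for every $k$ on every closed manifold of dimension $n\le 26$. In all dimensions we solve it when $k\ge (n-7)/2$, and for every $k$ when the Weyl tensor and its derivative have no common zero. These results include the non-variational range $3\le k<n/2$ without local conformal flatness. We also prove compactness of the solution set; for $k=2$ the dimension 26 is optimal. For general concave curvature functions we obtain existence and compactness when $n\le24$, and for generic metrics in all dimensions.

## 1. Introduction

Let $(M,g)$ be a smooth closed connected manifold of dimension $n\ge3$, with Weyl tensor $W$. Let $\lambda(g)$ denote the eigenvalues of the Schouten tensor
$$A_g=\tfrac1{n-2}\Big(\mathrm{Ric}_g-\tfrac{R_g}{2(n-1)}g\Big),$$
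and put $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We assume throughout:

* $\Gamma$ is an open convex symmetric cone with $\Gamma_n\subset\Gamma\subsetneq\Gamma_1$.
* $f\in C^\infty(\Gamma)\cap C(\overline\Gamma)$ is symmetric, concave and homogeneous of degree one. It satisfies $f>0$ and $\partial_if>0$ in $\Gamma$, $f=0$ on $\partial\Gamma$, and $f(\frac12,\dots,\frac12)=1$.

A metric is *admissible* if $\lambda(g)\in\Gamma$ everywhere. Given such a metric, the fully nonlinear Yamabe problem asks for an admissible metric $g_u=u^{4/(n-2)}g$ with
$$f(\lambda(g_u))=1. \tag{1}$$
Viaclovsky's *σ_k-Yamabe problem* is the case $f=\mathrm{const}\cdot\sigma_k^{1/k}$, $\Gamma=\Gamma_k$. The excluded cone $\Gamma_1$ gives the classical Yamabe problem.

Following [LN], define $\mu$ by $(-\mu,1,\dots,1)\in\partial\Gamma$. Put
$$\kappa=n\,\frac{\max(\mu-1,0)}{\mu+1}.$$
For $\Gamma_k$ we have $\mu=(n-k)/k$ and $\kappa=\max(n-2k,0)$.

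### Previous results

* After Chang–Gursky–Yang [CGY] treated $(n,k)=(4,2)$, Gursky–Viaclovsky [GV1] solved the σ_k problem in dimension four by volume comparison. Lai [La] recently completed that approach for $k>n/2$.
* Existence and compactness hold for $k>n/2$ (Gursky–Viaclovsky [GV2]). They hold more generally for $\mu\le1$, which includes $k=n/2$ (Li–Nguyen [LN]).
* Both hold on locally conformally flat manifolds (Guan–Wang [GW], Li–Li [LL1, LL2]).
* Existence holds for $k=2$ (Ge–Wang [GeW], Sheng–Trudinger–Wang [STW]). Compactness can fail for $k=2$ in every dimension $n\ge27$ (Deng–Lu–Wei [DLW]).
* For $k=1$, compactness holds for $n\le24$ (Khuri–Marques–Schoen [KMS]) and when $|W|+|\nabla W|>0$ (Li–Zhang [LZ]).

For $k\ge3$ the equation is variational only in the locally conformally flat case [BG]. Outside that case, existence for $3\le k<n/2$ and compactness for $2\le k<n/2$ have remained open. See Problems 1.1 and 1.2 of [LN].

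### New results

**Theorem 1.** *Let $g$ be admissible, and assume one of the following:*

1. *$n\le24$; or $n\le26$ and (1) is the σ_k equation, $2\le k\le n$;*
2. *$\kappa<8$;*
3. *$|W|+|\nabla W|>0$ everywhere on $M$.*

*Then (1) has a smooth admissible solution. If $(M,g)$ is not conformal to the round sphere, all solutions satisfy $\|\log u\|_{C^m}\le C(M,g,f,m)$ for every $m$.*

For $n\ge4$ the bundle of Weyl tensors has rank greater than $n$. By jet transversality, condition 3 therefore holds on an open dense set of metrics.

**Corollary 2.** *The σ_k-Yamabe problem is solvable for every admissible metric if $n\le\max(26,\,2k+7)$. For arbitrary $n$ and $k$, it is solvable for a $C^\infty$-open and dense set of admissible metrics.*

We do not settle existence when $n\ge27$, $3\le k<(n-7)/2$, and $W$ and $\nabla W$ have a common zero. Cases 1 and 2 use the positive mass theorem in dimension $n$. Case 3 uses it only for $n\le7$.

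### Method

By concavity, a solution of (1) is a supersolution of the Yamabe equation. Its difference from the highest bubble then satisfies a *linear* differential inequality. Other bubbles, and the region where ellipticity degenerates, enter this inequality with a favourable sign, so we never need to describe them.

This gives a sign for a quadratic form in the Taylor coefficients of the metric (Section 4). We compute the form in Section 3 and find the opposite sign. Hence the solution is extremely close to a Green's function in the neck. A monotonicity formula shows that admissibility forbids this (Sections 5 and 6).

The use of Taylor polynomials and a Pohozaev quadratic form follows Schoen's programme and [Br, KMS]. Comparison with the scalar-flat Green's metric was used for $k=2$ in [STW].

## 2. Preliminaries

Put $p=\frac{n+2}{n-2}$, $c_n=\frac{n-2}{4(n-1)}$, $a_n=\frac{n(n-2)}4$ and $L_g=-\Delta_g+c_nR_g$. For $y\in\mathbb R^n$ write $r=|y|$ and $\langle r\rangle=(1+r^2)^{1/2}$, and set
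$$U=\Big(\frac2{1+r^2}\Big)^{\frac{n-2}2},\qquad T=\frac{r^2-1}{r^2+1},\qquad \psi=TU,\qquad \mathcal L=-\Delta-pa_nU^{p-1}.$$
Then $-\Delta U=a_nU^p$. It is standard that the solutions of $\mathcal LZ=0$ tending to zero at infinity are spanned by $\psi$ and the $\partial_iU$. A bar denotes the mean over a Euclidean sphere centred at $0$, and $S^\circ$ is the trace-free part of $S$.

### Algebraic facts

Concavity, symmetry and homogeneity give
$$R\ge n(n-1)f(\lambda),\qquad R=n(n-1)f(\lambda)+\gamma|A^\circ|^2+O\big(|A-\tfrac12g|^3\big). \tag{2}$$
The expansion is at $A=\frac12g$, and $\gamma\ge0$ is a constant. For σ_k one has $\gamma=2(k-1)$.

If a symmetric matrix $S$ has eigenvalues in $\Gamma$ and $\nu$ is a unit vector, then
$$|S|\le C\operatorname{tr}S,\qquad \operatorname{tr}S-S(\nu,\nu)\le\frac{n-1}{n-1-\mu}\operatorname{tr}S. \tag{3}$$
Indeed, the permutations of a nonzero trace-free vector generate the hyperplane $\sigma_1=0$ as a convex cone. Since $\Gamma\ne\Gamma_1$, no such vector lies in $\overline\Gamma$. This proves the first inequality, and also $\mu<n-1$ and $\kappa<n-2$. For the second, average $S$ over the rotations fixing $\nu$ and use the definition of $\mu$.

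### Quoted results

**(A) Local estimates** [Ch, Theorem 1(a)]. Let $g_u$ be admissible with $f(\lambda(g_u))=K(x)u^{-s}$, where $K>0$ is smooth and $0\le s<4/(n-2)$. An upper bound for $u$ on a ball gives interior bounds for $\nabla\log u$ and $\nabla^2\log u$, independent of $f$. Once $u$ is also bounded below, Evans–Krylov and Schauder theory bound all derivatives.

**(B) Liouville theorem** [LL2]. On $\mathbb R^n$, the equation $f(\lambda(g_u))=u^{-s}$ has no positive admissible solution if $s>0$. If $s=0$, the solutions are the translates and conformal dilates of $U$.

**(C) Conformal normal coordinates** [LP]. For $\xi\in M$ there is a metric $g_\xi=\Theta_\xi^{4/(n-2)}g$, with $\Theta_\xi(\xi)=1$ and $d\Theta_\xi(\xi)=0$, in whose normal coordinates
$$g_\xi=\exp h(x),\qquad h(x)x=0,\qquad h=O(|x|^2),$$
and $\operatorname{tr}h$ vanishes to any prescribed order. All bounds are uniform in $\xi$. After scaling $g$, the coordinates are defined for $|x|<4$.

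**(D) Positive mass.** An admissible metric has $R>0$, so $L_{g_\xi}$ has a positive Green's function $G_\xi\sim|x|^{2-n}$. The metric $\hat g_\xi=G_\xi^{4/(n-2)}g_\xi$ on $M\setminus\{\xi\}$ is scalar flat. In the coordinates $z=x/|x|^2$, with $\rho=|z|$, it satisfies $\partial^i(\hat g_\xi-\delta)=O(\rho^{-1-i})$ uniformly in $\xi$.

If $\nabla^iW(\xi)=0$ for $0\le i\le(n-6)/2$, then $h=O(|x|^{\lfloor n/2\rfloor})$ and $\hat g_\xi$ is asymptotically flat of order greater than $(n-2)/2$; see [Br]. If moreover $M$ is not conformally round, then
$$\lim_{r\to\infty}\ -r\int_{\rho=r}\mathrm{Ric}_{\hat g_\xi}(\nu,\nu)>0, \tag{4}$$
where $\nu$ is the unit normal. The limit is a positive multiple of the ADM mass [MT]. Its positivity is the positive mass theorem, due to Schoen–Yau for $n\le7$; for arbitrary $n$ see [SY, BW].

One further result, from [KMS], is stated in Section 3.

### Reduction to an upper bound

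**Theorem 3.** *Assume the hypotheses of Theorem 1, and that $M$ is not conformally round. If $0\le s_j\to0$ and $u_j$ are admissible solutions of $f(\lambda(g_{u_j}))=u_j^{-s_j}$, then $\max u_j$ is bounded.*

*Proof of Theorem 1 from Theorem 3.* Consider the equation $f(\lambda(g_u))=u^{-s}$. At a maximum point of a solution,
$$(\max u)^{4/(n-2)-s}\ge\min f(\lambda(g)).$$
So by (A), an upper bound for $u$ bounds $\log u$ in every $C^m$. With $s_j=0$, Theorem 3 gives compactness.

Now fix $0<s<4/(n-2)$ and use the homotopy of [LL1],
$$f_t(\lambda)=f\big(t\lambda+\tfrac{1-t}{n}\sigma_1(\lambda)(1,\dots,1)\big),\qquad 0\le t\le1.$$
The metric $g$ is admissible for each $f_t$. The solutions of $f_t(\lambda(g_u))=u^{-s}$ are bounded uniformly in $t$: otherwise, rescaling at a maximum and using (A) would contradict (B).

The degree of [Li] is therefore independent of $t$. At $t=0$ the equation is the subcritical equation $L_gu=a_nu^{p-s}$, whose degree is $-1$; see [LN, §5]. So a solution exists at $t=1$. Let $s\to0$ and apply Theorem 3. On the round sphere existence is trivial. ∎

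## 3. The quadratic form

Fix $0<b<(n-2)/2$. Let $H(y)$ be a symmetric trace-free matrix of polynomials with $H(y)y=0$, whose terms have degrees in $[2,b)$. Let $Z$ be a smooth function with
$$\mathcal LZ=-c_n(\partial_i\partial_jH_{ij})U,\qquad Z(0)=0,\quad\nabla Z(0)=0,\qquad |\nabla^iZ|\le C_i\langle r\rangle^{b+2-n-i}. \tag{5}$$
The metrics $g^\sigma=(U+\sigma Z)^{4/(n-2)}e^{\sigma H}$ deform the round metric $g^0$. On compact sets,
$$R_{g^\sigma}=n(n-1)+\sigma^2\mathcal R+O(\sigma^3),\qquad A^\circ_{g^\sigma}=\sigma E+O(\sigma^2).$$
Define
$$I_1=-\int T\,\mathcal R\,dv_{g^0},\qquad I_2=\int T\,|E|^2_{g^0}\,dv_{g^0}\in(-\infty,+\infty].$$
The first integral converges because $2b<n-2$. We set $\gamma I_2=0$ if $\gamma=0$.

**Proposition 4.** *If $H\ne0$, then $I_1+\gamma I_2>0$ in each of these cases:*

* *(a) $\deg H\le3$;*
* *(b) $n\le24$;*
* *(c) $n\in\{25,26\}$ and $\gamma\ge2$.*

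### 3.1 A one-dimensional inequality

Put $t=\log r$ and $w=\cosh t$, so that $T=\tanh t$. Define
$$\Pi_q(\varphi)=\int_{\mathbb R}T\,w^{-q}\varphi^2\,dt.$$
Comparing $t$ with $-t$ shows that $\Pi_q(e^{dt})>0$ for $0<d<q/2$.

**Lemma 5.** *Let $q\le24$. Let $\varphi\neq0$ be a linear combination of functions $e^{dt}$, where the $d$ are integers of one parity and $3\le d<q/2$. Then $\Pi_q(\varphi)>0$.*

*Proof.* Write $\varphi=e^{d_0t}P(x)$ with $x=e^{2t}$, $d_0\ge3$ and $\deg P=j-1$. Put $K=q/2+1-d_0\in(1,10]$ and $B=q/2+d_0\ge K+5$. Up to a positive factor,
$$\Pi_q(\varphi)=\int_0^\infty(x-1)P^2\varrho\,dx,\qquad \varrho=x^{B-1}(1+x)^{-q-1}.$$
The weight $\varrho$ has finite moments up to order $2j-1$. Its orthogonal polynomial of degree $j$ is the Jacobi polynomial $J=\varrho^{-1}\partial_x^j[x^j(1+x)^j\varrho]$. It satisfies $J(0)>0$ and
$$\mathcal MJ:=x(1+x)J''+(B-(K-1)x)J'+j(K-j)J=0.$$
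Gaussian quadrature at the zeros of $J$ has positive weights and is exact for $(x-1)P^2$. So it suffices to show that $J$ has no zero in $(0,1]$.

Let $F=(1-x)e^{-x}$. Since $j(K-j)\le K^2/4$, on $[0,1]$ we have
$$e^x\mathcal MF\le x(1+x)(3-x)-(2-x)\big(6+(K-1)(1-x)\big)+\tfrac14K^2(1-x).$$
The right side is convex in $K$. At $K=1$ it equals $-\frac{47}4+\frac{35}4x+2x^2-x^3<0$. At $K=10$ it equals $-5+11x-7x^2-x^3<0$. Hence $\mathcal MF<0$ on $[0,1]$. If $x_0\le1$ were the first zero of $J$, we would get
$$0>\int_0^{x_0}\varrho\,J\,\mathcal MF=-x_0(1+x_0)\varrho(x_0)F(x_0)J'(x_0)\ge0.\qquad∎$$

We also use the following integration by parts, valid when the boundary terms vanish. If $a=w^{-j}\beta$, then
$$\int Tw^qa'^2=\int Tw^{q-2j}\Big[\beta'^2+j(q-j)\beta^2-j(q-j-2)w^{-2}\beta^2\Big]. \tag{6}$$

### 3.2 Separation of variables

Let $m=n-1$, and use norms and integrals on the cylinder $(\mathbb R\times S^m,\ dt^2+g_S)$. Then $H$ is a family $H(t)$ of trace-free tensors on $S^m$, and
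$$g^\sigma=\big(w+\sigma\zeta+O(\sigma^2)\big)^{-2}\big(dt^2+g_Se^{\sigma H}\big).$$
The Bianchi identity reads $dR=2n\operatorname{div}A^\circ$. Pair it with $\partial_t$, integrate over $\{t\le t_1\}$, and take the coefficient of $\sigma^2$. The boundary terms are $O(e^{(2b+2-n)t_1})$, and $\operatorname{div}_{g^0}\partial_t=-nT$. With $\tilde E=w^{2-n}E$ we obtain
$$I_1=\int\langle\tilde E,H'\rangle,\qquad I_2=\int Tw^n|\tilde E|^2. \tag{7}$$
The coefficient of $\sigma$ in the Bianchi identity shows that $\tilde E$ is divergence free on the cylinder.

By the conformal transformation law,
$$E=\Big(\frac{\dot{\mathrm{Ric}}}{n-2}-H+\frac T2H'+\frac{\nabla^2\zeta-\zeta\,dt^2}{w}\Big)^{\!\circ}. \tag{8}$$
Here $\dot{\mathrm{Ric}}$ is the linearized Ricci tensor of the cylinder. Its $tt$ part is $0$, its mixed part is $\frac12\operatorname{div}_SH'$, and its tangential part is $-\frac12H''+\dot{\mathrm{Ric}}_S(H)$.

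Expand $H$ in the standard orthogonal basis of trace-free tensor harmonics on $S^m$. The sum is finite. Each term is $\varphi(t)K$, where $K$ has an index $\ell\ge2$ and is of one of three types.

| $K$ | Exponents $d$ in $\varphi=\sum_d\varphi_de^{dt}$ |
|---|---|
| transverse and trace free | $\ell,\ \ell+2,\dots$ |
| the Lie derivative of $g_S$ along a divergence-free $V$ | $\ell+1,\ \ell+3,\dots$ |
| $(\nabla^2Y)^\circ$ | $\ell+2,\ \ell+4,\dots$ |

The Cartesian components of $K$, $V$, $Y$ respectively are spherical harmonics of degree $\ell$. The lists of exponents follow because $H_{ij}$, $\partial_jH_{ij}$ and $\partial_i\partial_jH_{ij}$ are polynomials. We give $K$, $V$, $Y$ respectively unit $L^2$ norm. In this section $\lambda=\ell(\ell+n-2)$.

By (5) and the description of the kernel of $\mathcal L$, the function $\zeta$ involves only the harmonics $Y$ from terms of the third type. Both forms in (7) split over the basis, so we may take $H=\varphi K$.

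In each type, the formulas below show that $E$ grows exactly like $e^{dt}$, where $d$ is the top exponent of $\varphi$. Thus $I_2=+\infty$ if $2d\ge n-4$. We compute $I_2$ only when $2d<n-4$. All boundary terms below then vanish.

**First type.** Here $\dot{\mathrm{Ric}}_S(K)=(n-2+\lambda/2)K$. So
$$E=\frac{\mathcal D\varphi}{2(n-2)w}K,\qquad\mathcal D\varphi=w(\lambda\varphi-\varphi'')+(n-2)w'\varphi'.$$
Integration by parts gives
$$4I_1=\Pi_{n-2}(\varphi')+\lambda\,\Pi_{n-2}(\varphi),\qquad 4I_2=(n-2)^{-2}\,\Pi_{n-2}(\mathcal D\varphi). \tag{9}$$
The exponents of $\mathcal D\varphi$ run from $\ell+1$ to $d+1$, because the coefficient of $e^{(\ell-1)t}$ cancels.

**Second type.** Put $\eta=\lambda-m$, so that $\operatorname{div}_SK=-\eta V$ and $\|K\|^2=2\eta$. The mixed part of (8) and $\operatorname{div}\tilde E=0$ give
$$\tilde E=\eta a\,(dt\otimes V+V\otimes dt)+a'K,\qquad a=-\frac{w^{2-n}\varphi'}{2(n-2)}.$$
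Thus $I_1=2\eta\int a'\varphi'$ and $I_2=2\eta\int Tw^n(a'^2+\eta a^2)$. Integrating by parts and using (6),
$$I_1=\frac\eta2\,\Pi_{n-2}(\varphi'),\qquad I_2=\frac{\eta}{2(n-2)^2}\Big[\Pi_{n-4}(\varphi'')+(\lambda+n-3)\Pi_{n-4}(\varphi')\Big]. \tag{10}$$

**Third type.** Put $\eta=\|K\|^2=(m-1)\lambda(\lambda-m)/m$, so that $\operatorname{div}_SK=-(\eta/\lambda)\,dY$. Since $\tilde E$ is trace free and divergence free, there is a function $a(t)$ with
$$\tilde E=aY\Big(dt^2-\frac{g_S}m\Big)+\frac{a'}\lambda(dt\otimes dY+dY\otimes dt)+\frac{a''-\lambda a/m}{\eta}K.$$
Write $\zeta=\zeta(t)Y$. The vanishing of the linearized scalar curvature says
$$\zeta''-nT\zeta'-(\lambda-m)\zeta+\frac{\eta w\varphi}{2m}=0.$$
Using this, the $tt$ and mixed parts of (8) become
$$w^{n-2}a=\Big(\frac{\zeta'}w\Big)'-\frac{\eta\varphi}{2m(n-2)},\qquad w^{n-2}a'=\frac{\lambda\zeta'}w-\frac{\eta\varphi'}{2(n-2)}.$$
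Eliminating $\zeta$, we find
$$\chi:=(w^{n-2}a')'-\lambda w^{n-2}a=-\frac{\eta}{2(n-2)}\Big(\varphi''-\frac\lambda m\varphi\Big). \tag{11}$$
Since $\lambda/m\le\ell^2$, the function $\chi$ has exactly the same exponents as $\varphi$.

Put $\beta=w^{n-3}a$. The operator $\beta\mapsto\chi$ sends $e^{jt}$ to
$$\tfrac12(j+\ell+1)(j-\ell-n+3)\,e^{(j+1)t}+\tfrac12(j-\ell-1)(j+\ell+n-3)\,e^{(j-1)t}.$$
It therefore maps the span of the exponents $\ell+1,\ell+3,\dots,d-1$ bijectively onto the span of the exponents $\ell+2,\ell+4,\dots,d$. By the maximum principle, (11) has only one solution $a$ tending to zero at $\pm\infty$. So $\beta$ lies in the first span and has top exponent $d-1$.

By (7) and (11),
$$I_1=-\int a'\Big(\varphi''-\frac\lambda m\varphi\Big)=\frac{2(n-2)}\eta\int a'\chi=\frac{(n-2)^2}{\eta}\int Tw^{n-2}(a'^2+\lambda a^2).$$
After expanding the squares and integrating by parts, both $\eta I_2$ and $\Pi_{n-4}(\chi)$ equal
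$$\int Tw^n\Big[a''^2+2(\lambda-n+2)a'^2+\lambda\big(\lambda-2n+(n-2)w^{-2}\big)a^2\Big].$$
Together with (6), this gives
$$\begin{aligned}I_1&=\frac{(n-2)^2}\eta\Big[\Pi_{n-4}(\beta')+(\lambda+n-3)\Pi_{n-4}(\beta)+(n-3)\Pi_{n-2}(\beta)\Big],\\ I_2&=\eta^{-1}\,\Pi_{n-4}(\chi).\end{aligned} \tag{12}$$

### 3.3 Proof of Proposition 4

In case (a) the third type does not occur, and every argument of $\Pi$ in (9) and (10) is a single exponential. This proves (a).

Let $n\le26$. Lemma 5 applies to every term in (9), (10) and (12), except for $I_1$ of the first type with $\ell=2$. In particular $I_2>0$ always.

In the remaining mode, $\lambda=2n$ and $\varphi=\sum x_ie^{2it}$ with $1\le i<(n-2)/4$. The moments $\int Tw^{2-n}e^{2lt}\,dt$ are a common positive multiple of
$$M_l=l\,\frac{\Gamma(\frac n2-1+l)\,\Gamma(\frac n2-1-l)}{\Gamma(\frac n2+1)\,\Gamma(\frac n2-3)},$$
where $\Gamma$ is Euler's function. So $I_1$ has matrix $(4ij+2n)M_{i+j}$, up to a positive factor. This is the Pohozaev form of Khuri–Marques–Schoen, restricted to tensors $P(|y|^2)W_{ikjl}y_ky_l$. They proved that it is positive definite for $n\le24$ [KMS, Appendix A]. This proves (b).

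In case (c) we have $i\le5$. Since $I_2>0$, we may take $\gamma=2$. We have
$$\mathcal De^{2it}=\alpha_ie^{(2i+1)t}-\beta_ie^{(2i-1)t},\qquad \alpha_i=(n-2i)(i+1),\quad\beta_i=(i-1)(n+2i).$$
Hence $I_1+2I_2$ is a positive multiple of the form with the rational $5\times5$ matrix
$$Q_{ij}=(4ij+2n)M_{i+j}+\frac{2}{(n-2)^2}\Big[\alpha_i\alpha_jM_{i+j+1}-(\alpha_i\beta_j+\alpha_j\beta_i)M_{i+j}+\beta_i\beta_jM_{i+j-1}\Big].$$
For $n=26$ this matrix is
$$\begin{pmatrix}448/3&385&3200/3&3400&13056\\385&3455/3&35300/9&15980&81872\\3200/3&35300/9&152960/9&825860/9&1988864/3\\3400&15980&825860/9&697272&7941924\\13056&81872&1988864/3&7941924&189148800\end{pmatrix}.$$
Gaussian elimination gives the following pivots, shown to three significant digits.

| $n$ | 1st | 2nd | 3rd | 4th | 5th |
|---|---|---|---|---|---|
| 25 | 146 | 181 | $1.14\cdot10^3$ | $5.76\cdot10^4$ | $2.59\cdot10^8$ |
| 26 | 149 | 159 | 739 | $1.53\cdot10^4$ | $2.82\cdot10^5$ |

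All are positive, which proves (c). ∎

For $n=27$ the fourth pivot is negative, in agreement with [DLW].

## 4. The highest bubble

Suppose Theorem 3 fails, so that $\max u_j=u_j(\xi_j)\to\infty$. We pass to subsequences freely and usually omit $j$.

Multiply $u$ by $(\max u)^{-(n-2)s/4}$. The maximum still tends to infinity, and now
$$f(\lambda(g_u))=(u/\max u)^{-s}\ge1.$$
Define $\varepsilon$ by $\max u=(2/\varepsilon)^{(n-2)/2}$. In the coordinates (C) at $\xi_j$, put
$$v(y)=\varepsilon^{(n-2)/2}(u/\Theta_{\xi_j})(\varepsilon y),\qquad \tilde h(y)=h(\varepsilon y),\qquad\tilde g=e^{\tilde h}.$$
Then $v(0)=U(0)$ and $\nabla v(0)=0$. By (A) and (B), $v$ and $\nabla v$ are bounded and $v\to U$ in $C^\infty_{loc}$. By (2),
$$L_{\tilde g}v=a_n(1+q)v^p\qquad\text{with }q\ge0\text{ on all of }M. \tag{13}$$

Let $D=\lfloor\kappa/2\rfloor$ and fix
$$\kappa/2<b<b'<\min\big(D+1,\tfrac{n-2}2\big).$$
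Let $H_j$ be the Taylor polynomial of $\tilde h$ of degree $D$; it is zero if $D<2$. Using any norm on polynomials, set
$$\omega=\|H_j\|+\varepsilon^b+\sqrt s\ \to0.$$
We may assume that $H_j/\omega\to H$ and $s/\omega^2\to s_\infty$. Since $b<D+1$, also $\tilde h/\omega\to H$ in $C^\infty_{loc}$.

Put $\hat r=\omega^{-1/b'}$. The quantities $\omega\hat r^b$ and $\omega^{-2}\hat r^{2-n}$ are positive powers of $\omega$, and $\varepsilon\hat r\le\varepsilon^{1-b/b'}$.

**Proposition 6.** *We have $\omega/\varepsilon^b\to1$. Moreover, for $r\le\hat r/2$, the function $\phi=v-U$ satisfies*
$$|\bar\phi|\le C\omega^2,\qquad\overline{|\phi|}\le C\big(\omega\langle r\rangle^{b+2-n}+\omega^2\big). \tag{14}$$

*Proof.* On $r\le\hat r$, the terms caused by $\operatorname{tr}h$ are smaller than any prescribed power of $\varepsilon$, provided the order in (C) is large. They are absorbed in every estimate below, so we calculate as if $\operatorname{tr}h=0$.

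Then $\Delta_{\tilde g}=\Delta$ on radial functions, and $\overline{\Delta_{\tilde g}\phi}=\Delta\bar\phi$. The linear part $\partial_i\partial_j\tilde h_{ij}$ of $R=R_{\tilde g}$ has mean zero on spheres, because $\tilde h(y)y=0$. Taylor's theorem gives $|\nabla^i\tilde h|\le C_i\omega\langle r\rangle^{b-i}$ for $r\le2/\varepsilon$. In that region, therefore,
$$|R|\le C\omega\langle r\rangle^{b-2},\qquad|\bar R|\le C\omega^2\langle r\rangle^{2b-2}. \tag{15}$$

Equation (13) can be written as
$$\mathcal L_j\phi:=(L_{\tilde g}-pa_nU^{p-1})\phi=-c_nRU+N, \tag{16}$$
where
$$N=a_n\big[qv^p+(v^p-U^p-pU^{p-1}\phi)\big]\ge0.$$
The sign follows from (13) and the convexity of $v\mapsto v^p$. Outside compact sets, it is all we use about $N$.

**Step 1: a lower barrier.** Choose $\eta>0$ so small that $U(\hat r)=o(\omega^2\hat r^{-\eta})$. On $r_0\le r\le\hat r$, the potential of $\mathcal L_j$ is at most $C(\omega\hat r^b+r_0^{-2})r^{-2}$ in absolute value. So for a large fixed $r_0$ and large $j$, on this annulus,
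$$\mathcal L_jr^{b+2-n}\ge cr^{b-n},\qquad\mathcal L_jr^{-\eta}>0.$$
In particular $\mathcal L_j$ obeys the maximum principle there.

Let $\theta=\omega+\max_{r\le r_0}|\phi|$. For large $C$, the function $\phi+C\theta r^{b+2-n}+\omega^2r^{-\eta}$ is a supersolution on the annulus and is nonnegative on its boundary. Hence
$$\phi\ge-C\theta\langle r\rangle^{b+2-n}-\omega^2\qquad(r\le\hat r). \tag{17}$$

**Step 2: the first-order limit.** On a fixed ball, subtract the fully nonlinear equations for $v$ and $U$. The result is a uniformly elliptic linear equation for $\phi$. Its coefficients are bounded, and its right side is $O(\omega)$, in every $C^i$. By (17), $\phi(0)=0$, Harnack's inequality and Schauder estimates, $\phi/\theta$ converges in $C^\infty_{loc}$ to some $Z$.

By (2), $N=O(\theta^2)$ locally. Thus
$$\mathcal LZ=-c_n\big(\lim\omega/\theta\big)(\partial_i\partial_jH_{ij})U,\qquad Z(0)=0,\quad\nabla Z(0)=0.$$
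The mean $\bar Z$ solves $\mathcal L\bar Z=0$ with $\bar Z(0)=0$, so it vanishes. Now (17) gives $\overline{|Z|}\le C\langle r\rangle^{b+2-n}$. Elliptic estimates on annuli give the pointwise bounds in (5).

If $\omega/\theta\to0$, then $Z=0$ by the description of the kernel of $\mathcal L$, whereas $\max_{r\le r_0}|Z|=1$. Hence $\theta\le C\omega$. From now on let $Z=\lim\phi/\omega$. It satisfies (5).

**Step 3: the spherical mean.** Averaging (16) gives
$$\mathcal L\bar\phi=F:=-c_n\bar RU-c_n\overline{R\phi}+\bar N.$$
The quotient $F/\omega^2$ converges locally uniformly, and $\bar\phi(0)=0$. So $\bar\phi=O(\omega^2)$ locally.

Put $P(r)=\int_0^r\psi F\,x^{n-1}dx$. Since $\mathcal L\psi=0$, for $2\le r\le r'\le\hat r$ we have
$$\frac{\bar\phi(r')}{\psi(r')}=\frac{\bar\phi(r)}{\psi(r)}-\int_r^{r'}\frac{P(x)}{x^{n-1}\psi(x)^2}\,dx. \tag{18}$$
In this range $\psi$ is comparable to $r^{2-n}$.

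Let $K=\omega^2+\max_{r\le\hat r}\bar\phi$. By (17), $\overline{|\phi|}\le C(K+\omega\langle r\rangle^{b+2-n})$. Using (15), $N\ge0$ and $2b<n-2$, we get
$$P(r')\ge P(r)-C\omega^2r^{2b+2-n}-C\omega\hat r^bK. \tag{19}$$
Taking $r=2$ in (18) and (19) gives $K\le C\omega^2+o(K)$. Hence $K\le C\omega^2$ and $P\ge-C\omega^2$.

Positivity of $v$ gives
$$\bar\phi(\hat r)\ge-U(\hat r)=-o(\omega^2). \tag{20}$$
Taking $r'=\hat r$ in (18), and using (19) and (20), yields $P(r)\le C\omega^2$ for $r\le\hat r/2$. Now (18) gives (14).

Let $P_\infty=\lim P/\omega^2$. We claim that
$$\limsup_{r\to\infty}P_\infty(r)\le0. \tag{21}$$
Otherwise (19) provides a fixed $r$ and $c>0$ such that $P\ge c\omega^2$ on $[r,\hat r]$ for large $j$. Then (18) gives $\bar\phi(\hat r)\le-c'\omega^2$, contradicting (20).

**Step 4: identification of the limit.** Let $R_1$ and $R_2$ be the linear and quadratic parts of the scalar curvature of $e^H$. Expand $c_nR_{g^\sigma}(U+\sigma Z)^p=L_{e^{\sigma H}}(U+\sigma Z)$ to second order and average. This gives
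$$c_nU^p\bar{\mathcal R}=c_n\bar R_2U+c_n\overline{R_1Z}-\tfrac12a_np(p-1)U^{p-2}\overline{Z^2}.$$
By (2), with a constant $c>0$ depending on $n$,
$$n(n-1)\,q/\omega^2\to\gamma|E|^2_{g^0}+c\,s_\infty\log(1+r^2).$$
Therefore
$$F/\omega^2\to c_nU^p\Big(-\bar{\mathcal R}+\gamma\overline{|E|_{g^0}^2}+c\,s_\infty\log(1+r^2)\Big).$$
Since $\psi U^pdy=T\,dv_{g^0}$, inequality (21) says
$$I_1+\gamma I_2+c\,s_\infty\int T\log(1+r^2)\,dv_{g^0}\le0. \tag{22}$$
The last integral is positive, as one sees by comparing $r$ with $1/r$.

Proposition 4 applies in each case of Theorem 1:

* In case 1, use (b), or (c) with $\gamma=2(k-1)\ge2$.
* In case 2, $D\le3$, so (a) applies.
* In case 3 we may assume $D\ge4$. The 3-jet of $h$ determines $W$ and $\nabla W$ at $\xi_j$, so $\omega\ge c\varepsilon^3$. Hence $\deg H\le3$, and (a) applies.

So (22) forces $H=0$. Then $Z=0$ and $I_1=I_2=0$, and (22) forces $s_\infty=0$. By the definition of $\omega$, we conclude that $\omega/\varepsilon^b\to1$. ∎

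## 5. Admissible metrics stay away from the Green's metric

In the notation of (D), let $\Omega_r=M\setminus\{|x|<1/r\}$ be the compact region bounded by $\{\rho=r\}$. In this section $r$ denotes a value of $\rho$. Put $\tau_0=\max(\mu-1,0)<n-2$.

**Proposition 7.** *Let $\tau_0<\tau<n-2$, $\xi_j\in M$ and $\rho_j\to\infty$. Suppose that $w_j>0$, that $w_j^{-2}\hat g_{\xi_j}$ is admissible on $\Omega_{8\rho_j}$, and that*
$$w_j\le1\ \text{ on }\{\rho=8\rho_j\},\qquad\min_{\rho=\rho_j}(1-w_j)\le C\rho_j^{-\tau}.$$
*Then $M$ is conformal to the round sphere.*

*Proof.* All operators refer to $\hat g=\hat g_{\xi_j}$. Its Schouten tensor $\hat A$ is trace free, divergence free and $O(\rho^{-3})$. Put
$$S=\nabla^2w+w\hat A=wA_{w^{-2}\hat g}+\frac{|\nabla w|^2}{2w}\hat g.$$
The eigenvalues of $S$ lie in $\Gamma$, and $\operatorname{tr}S=\Delta w$. So $V=1-w$ is superharmonic and $0\le V\le1$. Define
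$$m(r)=\min_{\rho=r}V,\qquad\Phi(r)=\int_{\Omega_r}\Delta w.$$
The function $m$ is nonincreasing. For $2\le r\le\rho_j$, the weak Harnack inequality and the interior $L^1$ estimates for nonnegative superharmonic functions give
$$\int_{r/2<\rho<2r}\big(V+r|\nabla V|+r^2|\Delta V|\big)\le Cr^nm(r),\qquad\Phi(3r/2)\le Cr^{n-2}m(r). \tag{23}$$
The second bound follows from the first, since $\Phi$ is nondecreasing and equals the flux of $-\nabla V$.

**Step 1: a monotonicity formula.** Fix $\tau_1\in(\tau_0,\tau)$. Let $\sigma\in[\tau,n-2)$, and let $\sigma'$ satisfy $\sigma<\sigma'<\sigma+1$ and $\sigma'\le n-2$. Suppose that $m(r)\le Kr^{-\sigma}$ on $[2,r_*]$, where $r_*\le\rho_j$. We claim that
$$m(r)\le C(r_*/r)^{\tau_1}m(r_*)+CKr^{-\sigma'}\qquad(2\le r\le r_*). \tag{24}$$

Put $\alpha=n-2-\tau_1\le n-1-\mu$ and $\mathcal T=(\Delta w)\hat g-S$. The Ricci identity and (3) give
$$\operatorname{div}\mathcal T=-(n-1)\hat A(\nabla w),\qquad\operatorname{tr}\mathcal T=(n-1)\Delta w,$$
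$$|\mathcal T|\le C\Delta w,\qquad\mathcal T(\nu,\nu)\le\tfrac{n-1}\alpha\Delta w.$$
Let $X$ be a vector field equal to $z$ for $\rho\ge2$ and to zero on $\Omega_1$. Then $\nabla X=\mathrm{Id}+O(\rho^{-1})$. Apply the divergence theorem to $\mathcal T(X,\cdot)$ on $\Omega_r$, and sum (23) over dyadic annuli:
$$\begin{aligned}(r+C)\Phi'(r)&\ge\alpha\Phi(r)-C\Phi(2)-C\int_{1<\rho<r}\big(\rho^{-1}|\Delta V|+\rho^{-2}|\nabla V|\big)\\&\ge\alpha\Phi(r)-CKr^{n-2-\sigma'}.\end{aligned}$$
Since $\alpha>n-2-\sigma'$, integration from $r$ to $r_*$ gives
$$r^{2-n}\Phi(r)\le C(r_*/r)^{\tau_1}m(r_*)+CKr^{-\sigma'}.$$
The spherical mean of $V$ satisfies
$$|S^{n-1}|\,r^{n-1}\bar V'(r)=-\Phi(r)+O\Big(r^{-1}\int_{\rho=r}|\nabla V|\Big).$$
By (23), there is a radius in $[r_*,3r_*/2]$ at which $\bar V\le Cm(r_*)$. Integrate from $r$ to that radius and use $m\le\bar V$. This proves (24).

**Step 2: improved decay.** Apply (24) with $\sigma=\tau$, $r_*=\rho_j$ and $K=K_j:=\max_{[2,\rho_j]}r^\tau m_j(r)$. This gives
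$$r^\tau m_j(r)\le C+CK_jr^{\tau-\sigma'}.$$
For $r$ larger than a fixed constant the last term is at most $K_j/2$. For smaller $r$ we use $m_j\le1$. Hence $K_j\le C$.

Pass to a subsequence such that $\xi_j\to\xi$, the metrics converge locally smoothly to $\hat g=\hat g_\xi$, $V_j\to V$ weakly-$*$ in $L^\infty_{loc}$, and the monotone functions $m_j$ converge pointwise to $m_\infty$. Then $m_\infty=O(r^{-\tau})$.

In (24), let $j\to\infty$ and then $r_*\to\infty$. Since $\tau_1<\sigma$, this shows that $m_\infty=O(r^{-\sigma})$ implies $m_\infty=O(r^{-\sigma'})$. After finitely many steps, $m_\infty=O(r^{2-n})$.

By (23) and (3), the limit $V\ge0$ is superharmonic, $\int_{r/2<\rho<2r}V\le Cr^2$, and
$$S=\hat A-V\hat A-\nabla^2V\quad\text{is a finite measure on }M\setminus\{\xi\}. \tag{25}$$

**Step 3: the Weyl tensor vanishes to high order.** Suppose that the first nonzero derivative of $W$ at $\xi$ has order $d-2$, with $2\le d\le(n-2)/2$. Then $n\ge6$ and $d+2\le n-2$.

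The metrics with components $\hat g_{ij}(rz)$ converge smoothly to $\delta$ on $\mathbb R^n\setminus\{0\}$ as $r\to\infty$. By (25) and the bound on $V$, their Schouten tensors are $O(r^{2-n})$ as distributions of order two on compact sets. Their Weyl tensors, multiplied by $r^d$, converge to a nonzero trace-free tensor $W_\infty$ that is homogeneous of degree $-d-2$.

So their full curvature tensors, multiplied by $r^d$, converge to $W_\infty$ as distributions. Hence $W_\infty$ satisfies the Euclidean second Bianchi identity. Being trace free, it is divergence free, and its components are therefore harmonic.

A harmonic function on $\mathbb R^n\setminus\{0\}$ that is homogeneous of degree in $[2-n,0)$ is a multiple of $\rho^{2-n}$. A constant tensor times $\rho^{2-n}$ is divergence free only if it is zero. This is a contradiction. Thus $\nabla^iW(\xi)=0$ for $i\le(n-6)/2$.

**Step 4: the mass.** Suppose $M$ is not conformally round, so that (4) holds. Take $0\le\eta\in C_c^\infty(1,2)$ with $\eta\ne0$, and put
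$$B_r=\eta(\rho/r)(\hat g-\nu\otimes\nu),\qquad k_r=\int_{\rho/r}^\infty\eta(x)\frac{dx}x.$$
Extend $k_r$ by a constant over $\Omega_r$. As $r\to\infty$:

* By (4), $\int\langle\hat A,B_r\rangle$ tends to a positive number.
* By the bound on $V$, $\int V\langle\hat A,B_r\rangle\to0$.
* Integrating by parts and comparing with the Euclidean metric,
$$-\int\langle\nabla^2V,B_r\rangle=-(n-1)\int V\Delta k_r+O(r^{-1})\ge-O(r^{-1}),$$
because $V$ is superharmonic and $k_r\ge0$.

Hence $\liminf\int\langle S,B_r\rangle>0$. This is impossible for the finite measure $S$, since the $B_r$ are bounded and their supports go to infinity. ∎

In case 3 of Theorem 1 with $n\ge8$, Step 3 already gives a contradiction, so Step 4 is not needed there.

## 6. Proof of Theorem 3

We return to the notation of Section 4, where now $\omega\sim\varepsilon^b$, and verify the hypotheses of Proposition 7.

Let $\mathcal G$ be the Green's kernel of $L_{\tilde g}$ on $(M,\tilde g=\varepsilon^{-2}g_{\xi_j})$. It satisfies $0<\mathcal G\le C\,\mathrm{dist}^{2-n}$. Put
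$$G=\Big(a_n\int_{\mathbb R^n}U^p\Big)\mathcal G(\cdot,0),\qquad G_0=2^{(n-2)/2}r^{2-n}.$$
Then $G$ is a constant multiple of $G_{\xi_j}$, and $G\sim G_0$ at $0$.

**The mean of $G$.** Cut off $G_0$ between $r=1/\varepsilon$ and $r=2/\varepsilon$, and apply Green's formula with (15). Since $0<b<n-2$,
$$|G-G_0|\le C\omega\langle r\rangle^bG_0\qquad(r\le1/\varepsilon).$$
Therefore
$$\Delta(\bar G-G_0)=c_n\bar RG_0+c_n\overline{R(G-G_0)}=O\big(\omega^2\langle r\rangle^{2b-2}G_0\big).$$
The omitted terms involving $\operatorname{tr}h$ obey the same bound. The difference $\bar G-G_0$ has no flux at $0$, and it is $O(\varepsilon^{n-2})$ at $r=1/\varepsilon$. Since $2b<n-2$, two integrations give
$$|\bar G-G_0|\le C\omega^2r^{2b}G_0\qquad(1\le r\le1/\varepsilon). \tag{26}$$

Put $r_1=\omega^{-2/n}$ and $\delta_1=r_1^{-2}\log r_1$. Then $r_1=o(\hat r)$ and $\omega^2r_1^{n-2}=r_1^{-2}$.

**An upper bound at one point.** By (14) and (26), $\bar v\le(1+C\delta_1)\bar G$ at $r=8r_1$. So
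$$v\le(1+C\delta_1)G\quad\text{at some point with }r=8r_1. \tag{27}$$

**A lower bound on a sphere.** Let $|y|=r_1$. By (13) and convexity,
$$v(y)\ge a_n\int_{|y'|<r_1/2}\mathcal G(y,y')\big(U^p+pU^{p-1}\phi\big)(y')\,dy'.$$
Harnack's inequality and interior estimates give
$$\mathcal G(y,y')=\mathcal G(y,0)\big(1+e\cdot y'+O(|y'|^2/r_1^2)\big),\qquad|e|\le C/r_1.$$
The linear term integrates to zero against $U^p$. So $U^p$ contributes $(1+O(\delta_1))G(y)$.

For $\phi$, use the first bound in (14) on the constant term of the kernel, and the second bound on the remaining terms. The contribution is at most $CG(y)$ times
$$\omega^2r_1^{n-2}+\frac\omega{r_1}\int_0^{r_1}\langle r\rangle^{b-2}dr\le Cr_1^{-2}.$$
Hence
$$v\ge(1-C_1\delta_1)G\quad\text{on }\{r=r_1\}. \tag{28}$$

**Conclusion.** Set
$$w_j=\big((1-C_1\delta_1)G/v\big)^{2/(n-2)},\qquad\rho_j=\frac1{8\varepsilon r_1}\asymp\varepsilon^{-(1-2b/n)}\to\infty.$$
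The metric $w_j^{-2}\hat g_{\xi_j}$ is a constant multiple of $g_{u_j}$, so it is admissible. By (28), $w_j\le1$ on $\{\rho=8\rho_j\}$. By (27),
$$\min_{\rho=\rho_j}(1-w_j)\le C\delta_1\le C\varepsilon^{4b/n}|\log\varepsilon|.$$
Since $n\tau_0/(\tau_0+2)=\kappa<2b$, we can choose $\tau\in(\tau_0,n-2)$ with $n\tau/(\tau+2)<2b$. This inequality is equivalent to $4b/n>\tau(1-2b/n)$, so $\delta_1=o(\rho_j^{-\tau})$.

By Proposition 7, $M$ is conformally round, contrary to the hypothesis. This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎
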